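\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=3cm,right=3cm,top=3.5cm,bottom=3cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vs}{\varsigma}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\DeclareMathOperator{\Var}{Var}

\title{The inviscid Burgers equation with space-time white noise forcing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the inviscid Burgers equation on the line forced by space-time white noise. This noise injects energy at an infinite rate, so the entropy and kinetic theories do not apply, and the equation is critical for its scaling. We prove that the solutions of the regularized equations converge in probability as the viscosity and the correlation length of the noise vanish, in any order, and that the limit does not depend on the regularization. In particular, the stochastic Burgers equation with white noise forcing has a vanishing viscosity limit. The limit is a function of the noise, given by a renormalized Lax--Oleinik formula. It has every negative H\"older regularity and is not a measure, yet it satisfies the $L^1$-contraction property.
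\end{abstract}

\subjclass[2020]{60H15, 35R60, 35L65, 60K37}
\keywords{stochastic conservation laws, Burgers equation, space-time white noise, vanishing viscosity, renormalization}

\maketitle

\section{Introduction}

This article is concerned with the scalar conservation law
\begin{equation}\label{eq}
\begin{split}
\dd u+\partial_x\big(u^2/2\big)\,\dd t&=\dd W,\qquad t>0,\ x\in\R,\\
u(0)&=u_0,
\end{split}
\end{equation}
where $\dd W$ is space-time white noise and $u_0$ is bounded. Its natural approximations are
\begin{equation}\label{eq:reg}
\dd u+\partial_x\big(u^2/2\big)\,\dd t=\frac{\nu}{2}\,\partial_x^2u\,\dd t+\rho_\eps*\dd W,
\end{equation}
with a viscosity $\nu\ge0$ and a spatial mollifier $\rho_\eps$ of width $\eps\ge0$. We show that their solutions converge in probability as $\max\{\nu,\eps\}\to0$. The limit depends neither on the mollifier nor on the relative size of $\nu$ and $\eps$, and either parameter may be zero throughout.

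Conservation laws with an It\^o forcing $\sum_kg_k(x,u)\,\dd W^k$ are well understood when the $g_k$ are regular in $x$, see \cite{FN,DV}. Fluxes that are rough in time were treated in \cite{LPS,FG,DGHT}, and Hofmanov\'a \cite{Hof} combined a rough flux with an It\^o forcing. These theories rest on an entropy balance, in which the forcing enters through $\sum_kg_k^2$, and on a doubling of variables, which uses the continuity of $g_k$ in $x$. For white noise the sum is infinite. The Burgers flux also admits a variational theory, developed in \cite{EKMS,BCK} and more recently in \cite{Li}. With a fixed positive viscosity, white noise forcing has been studied since \cite{BCJ,DDT}, but there it is the heat semigroup that controls the noise.

The source of the difficulty is that \eqref{eq} is formally invariant under $u\mapsto u(\lambda\,\cdot,\lambda\,\cdot)$. Every dyadic scale contributes a velocity of order one, so that $u$ should not be a function and $u^2$ has to be renormalized. Moreover, there is no linear part that dominates at small scales, as required by the theory of singular stochastic PDEs \cite{Hai}. The same scaling was predicted in \cite{FNS,MHKZ} to govern the viscous equation at large distances.

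The closest earlier results concern the underlying variational problem, in which a curve minimizes its Dirichlet energy plus the white noise mass of the region below it. Dembin, Elboim, Hadas and Peled \cite{DEHP} and Dembin, Elboim and Peled \cite{DEP} bounded the fluctuations in models of this type by means of shear invariance. For a version with discrete time, Otto, Palmieri and Wagner \cite{OPW} identified the logarithmic divergence of the minimal energy and proved that the minimizers are tight as the cutoff is removed. To our knowledge, convergence was not known for any regularization.

Our argument compares two regularizations, whose minimal actions we denote by $L^1$ and $L^2$. Take a minimizer for the first one and sum $L^2$ over its pieces in finer and finer dyadic partitions. These sums increase, and we establish three facts about them.
\begin{enumerate}
\item Their total increase is bounded, however many scales are involved. The reason is that a minimizer, observed at any scale, has bounded entropy per step.
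\item If $L^1-L^2$ is noticeably random at some scale, then the sums increase by a definite amount near that scale. Hence there is a small scale at which $L^1-L^2$ is almost deterministic.
\item The entropy bound carries this information to the macroscopic scale without loss. This is where the critical scaling is used.
\end{enumerate}
For the second fact we steer the minimizer through a typical piece of the noise by a Cameron--Martin shift. This idea comes from the uniqueness proof of Gwynne and Miller \cite{GM} for the Liouville quantum gravity metric, and the counting follows the modification argument of van den Berg and Kesten \cite{BK}. The use of shear invariance in Lemma \ref{lem:point} and Lemma \ref{lem:typical} is in the spirit of \cite{DEHP,DEP,OPW}.

Section \ref{sec:main} contains the definitions and the main result, Theorem \ref{thm:main}. Section \ref{sec:apriori} collects the properties of the regularized problems and proves bounds that are uniform in the regularization. Section \ref{sec:unique} carries out the comparison described above. In Section \ref{sec:exist} we pass to the limit and derive the properties of the solution.

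\section{Definitions and the main result}\label{sec:main}

We realize the noise as an isonormal Gaussian process $W$ on $L^2(\R^2)$, the first coordinate being time. A \emph{regularization} is a triple $\alpha=(\nu,\eps,\rho)$, where $\nu,\eps\ge0$,
\[
|\alpha|:=\max\{\nu,\eps\}>0,
\]
and $\rho\in C_c^\infty(-1,1)$ is a probability density. We put $\rho_\eps=\eps^{-1}\rho(\cdot/\eps)$, $\rho_0=\delta_0$ and $\lambda\alpha=(\lambda\nu,\lambda\eps,\rho)$.

\subsection{Notations}

The norm of $L^p(\Omega)$ is $\|\cdot\|_p$. If $F$ is a functional of the noise, $F[W']$ is its value on another noise $W'$. Constants never depend on $\alpha$. For $P=(s,x;t,y)$ with $s<t$, we let $\ell_P$ be the affine path from $(s,x)$ to $(t,y)$ and put
\[
k(P)=\frac{(y-x)^2}{2(t-s)},\qquad w(P)=1+|x|+|y|,\qquad P_0=(0,0;1,0).
\]
For a function $B$ on $\R$ and $\vs,\nu>0$ we write
\[
M^0_\vs B=\min_z\Big\{\frac{z^2}{2\vs}+B(z)\Big\},\qquad
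M^\nu_\vs B=-\nu\log\int_\R\exp\Big(-\frac1\nu\Big(\frac{z^2}{2\vs}+B(z)\Big)\Big)\frac{\dd z}{\sqrt{2\pi\nu\vs}}.
\]

\subsection{Definitions}

Let $\Theta_\eps$ be the distribution function of $\rho_\eps$. For a continuous path $\gamma:[s,t]\to\R$ set
\[
g_\gamma(r,z)=\ind_{[s,t]}(r)\big(\Theta_\eps(\gamma_r-z)-\ind_{z\le0}\big),\qquad V^\eps(\gamma)=W(g_\gamma).
\]
Thus $V^0(\gamma)$ is the signed noise mass between the time axis and the graph of $\gamma$. If $g'$ corresponds to a second regularization, then
\begin{equation}\label{eq:area}
\|g_\gamma\|_{L^2}^2\le\int_s^t(|\gamma_r|+2\eps)\,\dd r,\qquad
\|g_\gamma-g'_{\gamma'}\|_{L^2}^2\le\int_s^t\big(|\gamma_r-\gamma'_r|+2\max\{\eps,\eps'\}\big)\,\dd r.
\end{equation}
Let $v^\eps(t,x)$ be the value of $V^\eps$ on the constant path $x$ over $[0,t]$. For $\eps>0$ it is smooth in $x$, and
\begin{equation}\label{eq:ibp}
V^\eps(\gamma)=v^\eps(t,\gamma_t)-v^\eps(s,\gamma_s)-\int_s^t\partial_xv^\eps(r,\gamma_r)\dot\gamma_r\,\dd r
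\end{equation}
defines $V^\eps$ for all $H^1$ paths at once.

\begin{defin}[Action kernel]
Let $P=(s,x;t,y)$. If $\nu=0$, then $L^\alpha(P)$ is the minimum of the action
\[
A(\gamma)=\frac12\int_s^t\dot\gamma_r^2\,\dd r+V^\eps(\gamma)
\]
over $H^1$ paths from $(s,x)$ to $(t,y)$. If $\nu>0$, then
\[
L^\alpha(P)=k(P)-\nu\log\mathbf E\,e^{-V^\eps(\gamma)/\nu},
\]
where $\mathbf E$ averages over the Brownian bridge from $(s,x)$ to $(t,y)$ with diffusivity $\nu$. We set
\[
\mu_\alpha(t)=\E L^\alpha(0,0;t,0),\qquad c_\alpha=\mu_\alpha(1).
\]
\end{defin}

\begin{defin}[Regularized solution]
Let $u_0\in L^\infty(\R)$ and $h_0(x)=\int_0^xu_0$. The solution of \eqref{eq:reg} is $u^\alpha=\partial_yh^\alpha$, where
\begin{equation}\label{eq:h}
h^\alpha(t,y)=M^\nu_t\big[z\mapsto h_0(y+z)+(L^\alpha-k)(0,y+z;t,y)\big].
\end{equation}
\end{defin}

For $\nu=0$ this is the Lax--Oleinik formula for the entropy solution. For $\nu>0$ it is the Cole--Hopf formula.

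\subsection{The main result}

Locally uniform convergence in $L^p(\Omega)$ means that the supremum of the difference over any compact set tends to zero in $L^p(\Omega)$.

\begin{thm}\label{thm:main}
There is a continuous random function $\cL(s,x;t,y)$, $0\le s<t$, $x,y\in\R$, with the following properties.
\begin{enumerate}
\item[(i)] As $|\alpha|\to0$, $L^\alpha-c_\alpha(t-s)$ converges to $\cL$ locally uniformly in $L^p(\Omega)$ for all $p<\infty$. For every $u_0\in L^\infty(\R)$, $h^\alpha-c_\alpha t$ converges in the same sense on $[0,\infty)\times\R$ to
\[
h(t,y)=\min_{x\in\R}\big\{h_0(x)+\cL(0,x;t,y)\big\},\qquad h(0,\cdot)=h_0.
\]
In particular, $u^\alpha$ converges to $u:=\partial_yh$ in $C([0,T];W^{-1,\infty}_{\rm loc}(\R))$ in probability.
\item[(ii)] The function $\cL(s,\cdot;t,\cdot)$ is determined by the noise on $[s,t]\times\R$, and
\[
\cL(s,x;t,y)=\min_z\big\{\cL(s,x;r,z)+\cL(r,z;t,y)\big\},\qquad s<r<t.
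\]
There is $b>0$ such that the processes $\cL(\lambda P)$ and $\lambda\cL(P)-b\lambda(t-s)\log\lambda$ have the same law for every $\lambda>0$. Moreover, $c_\alpha\to-\infty$.
\item[(iii)] Almost surely, for all $t>0$ and all bounded initial data with $u_{1,0}-u_{2,0}\in L^1(\R)$, the difference $u_1(t)-u_2(t)$ is a finite measure and
\[
\big(u_1(t)-u_2(t)\big)^+(\R)\le\|(u_{1,0}-u_{2,0})^+\|_{L^1}.
\]
\item[(iv)] For every $t>0$, almost surely, $h(t,\cdot)$ is locally H\"older continuous of every order less than one. Almost surely, for almost every $t>0$, the distribution $u(t)$ is not a measure on any interval.
\end{enumerate}
\end{thm}

We call $u$ the solution of \eqref{eq}. It is defined as a limit, and we do not give an intrinsic characterization or a rate of convergence. The proof relies on the Galilean invariance of the quadratic flux.

\subsection{Application to large scales and to a rough flux}

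Let $\bar u$ solve \eqref{eq:reg} with $\nu=1$, $\eps=0$ and $u_0=0$. Then $\bar u(\lambda t,\lambda x)$ has the law of the solution with viscosity $1/\lambda$. By Theorem \ref{thm:main} it converges in law, as $\lambda\to\infty$, to the solution of \eqref{eq}. This confirms the dynamic exponent $1$ predicted in \cite{FNS,MHKZ} and identifies the scaling limit.

A rough linear flux may also be added. Let $z$ be a continuous path with $z_0=0$, and let $u^\alpha$ be driven by the sheared noise $W^z$ defined in Section \ref{sec:apriori}. Then $u^\alpha(t,x-z_t)$ solves \eqref{eq:reg} with the term $\partial_xu\,\dd z$ added on the left. Since $W^z$ is a white noise, these solutions converge as well.

\section{Elements of the variational theory}\label{sec:apriori}

In this section we drop $\alpha$ from the notation. For fixed endpoints, $\langle\cdot\rangle$ denotes the average over the bridge weighted by $e^{-V^\eps/\nu}$ if $\nu>0$, and the evaluation at a measurably chosen minimizer if $\nu=0$. For $\nu>0$ we use jointly measurable versions. The identities below then hold almost surely for fixed endpoints, and they extend to all endpoints once continuity has been established in Proposition \ref{prop:X}. For $\nu=0$ the kernel is continuous from the outset.

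\subsection{Exact identities}

For fixed $\alpha$, the variables $L(0,0;t,0)$ and $\langle\int_0^t|\gamma|\rangle$ have moments of all orders, bounded for $t\le1$. For $\nu=0$ this, and the existence of minimizers, follows from \eqref{eq:ibp}, because the stationary Gaussian field $\partial_xv^\eps$ grows at most logarithmically in $x$. For $\nu>0$, Jensen's inequality and \eqref{eq:area} show that $\mathbf Ee^{-V^\eps/\nu}$ has all positive and negative moments. These bounds are not uniform in $\alpha$.

\emph{Composition.} Let $P=(s,x;t,y)$, $s<r<t$ and $\vs=(r-s)(t-r)/(t-s)$. Splitting paths at time $r$ gives
\begin{equation}\label{eq:comp}
\begin{gathered}
L(P)=k(P)+M^\nu_\vs B,\\
B(z)=(L-k)(s,x;r,\ell_P(r)+z)+(L-k)(r,\ell_P(r)+z;t,y).
\end{gathered}
\end{equation}
For $\nu>0$, the integrand of $M^\nu_\vs B$ is proportional to the density of $\gamma_r-\ell_P(r)$ under $\langle\cdot\rangle$.

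\emph{Quadrangle inequality.} If $x\le x'$ and $y\le y'$, then
\begin{equation}\label{eq:monge}
L(s,x;t,y)+L(s,x';t,y')\le L(s,x;t,y')+L(s,x';t,y).
\end{equation}
Indeed, two paths contributing to the right side must meet, and we exchange them after their first meeting. For $\nu>0$ this is the argument of \cite{KM}. It applies because the exchange preserves $g_\gamma+g_{\gamma'}$.

\emph{Symmetries.} For a continuous path $\psi$, the formula $W^\psi(g)=W\big((r,z)\mapsto g(r,z-\psi_r)\big)$ defines a white noise, and
\begin{equation}\label{eq:shear}
V^\eps(\gamma+\psi)=V^\eps(\gamma)[W^\psi]+V^0(\psi).
\end{equation}
Likewise, for $T(t,x)=(t_0+\lambda t,\,x_0+\lambda\xi t+\lambda x)$, the formula $W^T(g)=\lambda^{-1}W(g\circ T^{-1})$ defines a white noise. For space-time points $\mathsf p,\mathsf q$ we have
\begin{equation}\label{eq:affine}
L^\alpha(T\mathsf p;T\mathsf q)=\lambda L^{\alpha/\lambda}(\mathsf p;\mathsf q)[W^T]+\Gamma(\mathsf q)-\Gamma(\mathsf p).
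\end{equation}
Here $\Gamma(t,x)$ is the sum of $\lambda(\xi x+\xi^2t/2)$ and the value of $V^0$ on the segment from $T(0,0)$ to $T(t,0)$. It does not depend on $\alpha$. For $\nu=0$ the same identity holds for the action of each path. The law of $L$ is also invariant under time reversal.

We define $R$ and $U$, both set to zero when $s=t$, by
\[
L(P)=k(P)+V^0(\ell_P)+\mu(t-s)+R(P)=k(P)+c\,(t-s)+U(P).
\]
By \eqref{eq:affine}, $R(P)$ is centred and has the law of $R(0,0;t-s,0)$, jointly for all regularizations.

\emph{Concentration.} If $F$ has a Malliavin derivative $DF$ and $p\ge2$, then
\begin{equation}\label{eq:pisier}
\|F-\E F\|_p\le C\sqrt p\,\big\|\,\|DF\|_{L^2}\big\|_p,\qquad \Var F\le\E\|DF\|_{L^2}^2,
\end{equation}
see \cite{Pis}. We have $DL(P)=\langle g_\gamma\rangle$. For $\nu>0$ this follows by differentiation. For $\nu=0$, the function $L(P)$ is concave along every Cameron--Martin line and $g_\gamma$ is a supergradient, so it is the derivative almost surely.

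\subsection{Uniform bounds}

We begin with an elementary lemma.

\begin{lemma}\label{lem:M}
Let $\beta\in(0,1)$, $\nu\in[0,1]$, $\vs\in(0,1]$ and $Y\ge1$. Assume that
\[
|B(z)-B(0)|\le Y(1+|z|),\qquad |B(z)-B(z')|\le Y(1+|z|)|z-z'|^\beta\quad\text{for }|z-z'|\le1.
\]
Then:
\begin{enumerate}
\item[(a)] $|M^\nu_\vs B-B(0)|\le CY^2\vs^{\beta/2}$;
\item[(b)] every minimizer in $M^0_\vs B$ satisfies $|z|\le CY\sqrt\vs$;
\item[(c)] $|M^\nu_\vs B-M^0_\vs B|\le C_\vs Y^2\nu^\beta$, where $C_\vs$ is bounded for $\vs$ away from zero.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $|B(z)-B(0)|\le a_0+a_1|z|$ with $a_0=Y\vs^{\beta/2}$ and $a_1=3Y\vs^{(\beta-1)/2}$. A standard Gaussian variable $Z$ satisfies $\log\mathbf Ee^{\lambda|Z|}\le\lambda+\lambda^2/2$ for $\lambda\ge0$. So the left side of (a) is at most $a_0+a_1\sqrt{\nu\vs}+a_1^2\vs/2$. Claim (b) follows from $z^2/(2\vs)\le Y(1+|z|)$.

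For (c), let $\Psi(z)=z^2/(2\vs)+B(z)-M^0_\vs B\ge0$. Within distance $\nu$ of a minimizer, $\Psi\le C_\vs Y^2\nu^\beta$. Everywhere, $\Psi\ge z^2/4-2Y^2$. Hence
\[
2\nu\exp(-C_\vs Y^2\nu^{\beta-1})\le\int e^{-\Psi/\nu}\,\dd z\le CY,
\]
and we take logarithms.
\end{proof}

\begin{lemma}\label{lem:point}
Let $|\alpha|\le1$, $\tau\le1$ and $p\ge2$. For the endpoints $(0,0)$ and $(\tau,0)$,
\[
\|R(0,0;\tau,0)\|_p\le Cp^{2/3}\tau^{1/2},\qquad \big\|\langle|\gamma_r-\gamma_{r'}|\rangle\big\|_p\le Cp^{1/3}|r-r'|^{1/2}.
\]
\end{lemma}

\begin{proof}
Write $R=R(0,0;\tau,0)$ and $\Lambda=\|R\|_p+p^{2/3}<\infty$. Let $\delta=r-r'>0$. Define $\psi$ by $\psi_0=0$ and $\dot\psi=\lambda(\ind_{[r',r]}-\delta/\tau)$, where $\lambda>0$. Then $\psi_\tau=0$, $\int\dot\psi^2\le\lambda^2\delta$, $|\psi|\le\lambda\delta$ and $\int\dot\psi\,\dd\gamma=\lambda(\gamma_r-\gamma_{r'})$.

For $\nu>0$, the Cameron--Martin formula for the bridge and \eqref{eq:shear} give
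\[
\nu\log\big\langle e^{\pm\lambda(\gamma_r-\gamma_{r'})/\nu}\big\rangle=\frac12\int\dot\psi^2+R-R[W^{\pm\psi}]-V^0(\pm\psi).
\]
For $\nu=0$, the right side bounds $\pm\lambda(\gamma_r-\gamma_{r'})$ from above, as one sees by using $\gamma\mp\psi$ as a competitor for the noise $W^{\pm\psi}$. In both cases,
\[
\lambda\big\|\langle|\gamma_r-\gamma_{r'}|\rangle\big\|_p\le\nu\log2+\lambda^2\delta/2+4\|R\|_p+C\sqrt{p\lambda\delta}.
\]
The choice $\lambda=\sqrt{\Lambda/\delta}$ yields $\|\langle|\gamma_r-\gamma_{r'}|\rangle\|_p\le C\sqrt{\Lambda\delta}$. Now \eqref{eq:pisier} and \eqref{eq:area} give $\|R\|_p\le C\sqrt{p\tau}\,\Lambda^{1/4}$. Therefore $\Lambda\le Cp^{2/3}$, and both claims follow.
\end{proof}

Let $\Delta$ be the set of $P=(s,x;t,y)$ with $0\le s\le t\le1$. Write $\tilde\mu(t)=\mu(t)-ct$.

\begin{prop}\label{prop:X}
There is a universal $\beta\in(0,1)$ with the following property. For $|\alpha|\le1$, let $X=X_\alpha$ be the smallest number $X\ge1$ such that
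\[
|U(P)|\le Xw(P),\qquad |U(P)-U(P')|\le Xw(P)|P-P'|^\beta
\]
for all $P,P'\in\Delta$ with $|P-P'|\le1$. Then $\|X\|_p\le Cp^{3/4}$ for all $p\ge2$. In particular, $\E e^{\lambda X}\le C_\lambda$ for every $\lambda$. Moreover, $\tilde\mu$ is H\"older continuous on $[0,1]$, uniformly in $\alpha$.
\end{prop}

\begin{proof}
\emph{Step 1:} We show that if $P,P'\in\Delta$ have the same time coordinates, then
\begin{equation}\label{eq:space}
\|R(P)-R(P')\|_p\le Cp\,|P-P'|^{1/4}.
\end{equation}
By symmetry and Lemma \ref{lem:point}, it suffices to compare $(0,0;\tau,0)$ with $(0,0;\tau,r)$, where $0<r\le1$ and $\tau>2\sqrt r$. Put $\sigma=\sqrt r$. Let $(y,y')$ be $(0,r)$ or $(r,0)$, and set
\[
D(z)=L(\tau-\sigma,z;\tau,y')-L(\tau-\sigma,z;\tau,y).
\]
By composition, and by Jensen's inequality if $\nu>0$,
\[
L(0,0;\tau,y')-L(0,0;\tau,y)\le\langle D(\gamma_{\tau-\sigma})\rangle,
\]
where the paths end at $(\tau,y)$. For $j\in\Z$, the contribution of $k$ to $D(j)$ is at most $(1+|j|)r/\sigma$. By Lemma \ref{lem:point}, the rest of $D(j)$ has $L^p$ norm at most $Cp^{2/3}r^{1/4}$, uniformly in $j$. Since $D$ is monotone by \eqref{eq:monge}, and $\sum_j(1+|j|)^{-2p}$ is bounded, we get
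\[
|D(z)|\le D^*(1+|z|),\qquad\|D^*\|_{2p}\le Cp^{2/3}r^{1/4}.
\]
Also $\|\langle|\gamma_{\tau-\sigma}|\rangle\|_{2p}\le Cp^{1/3}$. Using both orders of $(y,y')$, we obtain the bound $Cp\,r^{1/4}$ for the increment of $L$. The increments of $k$ and $V^0(\ell_P)$ are smaller, so \eqref{eq:space} follows.

\emph{Step 2:} Let $\tau,\sigma>0$ and $\tau+\sigma\le1$. Apply \eqref{eq:comp} to $(0,0;\tau+\sigma,0)$ at time $\tau$. By \eqref{eq:space} and Kolmogorov's criterion, the function $B$ satisfies the hypotheses of Lemma \ref{lem:M} with exponent $1/8$ and $\|Y\|_p\le Cp$. Part (a) of that lemma gives
\begin{equation}\label{eq:time}
\big\|L(0,0;\tau+\sigma,0)-L(0,0;\tau,0)-L(\tau,0;\tau+\sigma,0)\big\|_p\le Cp^2\min\{\tau,\sigma\}^{1/16}.
\end{equation}
Thus $|\tilde\mu(\tau+\sigma)-\tilde\mu(\tau)-\tilde\mu(\sigma)|\le C\min\{\tau,\sigma\}^{1/16}$. For $t\le1/2$ this yields
\[
|\tilde\mu(t)|\le\tfrac12|\tilde\mu(2t)|+Ct^{1/16},\qquad|\tilde\mu(1-t)|\le|\tilde\mu(t)|+C.
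\]
As $\tilde\mu$ is bounded for fixed $\alpha$, we deduce first that $\sup|\tilde\mu|\le C$ and then that $|\tilde\mu(t)|\le Ct^{1/16}$. So $\tilde\mu$ is uniformly H\"older continuous.

\emph{Step 3:} By \eqref{eq:time}, Lemma \ref{lem:point} and shear invariance, moving an endpoint of $P$ along the line $\ell_P$ by a time $\sigma$ changes $R$ by at most $Cp^2\sigma^{1/16}$ in $L^p$. To change $t$ into $t+\sigma$ at fixed $y$, we distinguish two cases. If $t+\sigma-s\le\sqrt\sigma$, both values of $R$ are small by Lemma \ref{lem:point}. Otherwise we combine a move along the line with a spatial move of size at most $w\sqrt\sigma$. The variable $s$ is treated in the same way. Altogether,
\[
\|R(P)-R(P')\|_p\le Cp^2w(P)^{1/4}|P-P'|^{1/16},\qquad|P-P'|\le1.
\]
We interpolate this bound, with weight $1/16$, with $\|R\|_p\le Cp^{2/3}$. The field $V^0(\ell_P)$ is Gaussian, with variance at most $w(P)$ and increments of variance at most $Cw(P)|P-P'|$. Hence
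\[
\|U(P)\|_p\le Cp^{3/4}w(P)^{1/2},\qquad\|U(P)-U(P')\|_p\le Cp^{3/4}w(P)^{1/2}|P-P'|^{1/256}.
\]
We apply Kolmogorov's criterion on unit boxes, with $\beta=1/512$ and $p$ large, and sum the $p$-th powers over the boxes. The sum converges thanks to the spare factor $w^{-p/2}$.
\end{proof}

Lemma \ref{lem:M} now applies to \eqref{eq:comp} with $Y=CXw(P)$.

\begin{cor}\label{cor:mid}
Let $|\alpha|\le1$, $P\in\Delta$, $s<r<t$ and $G(z)=L(s,x;r,z)+L(r,z;t,y)$. Then every minimizer $z$ of $G$ satisfies
\[
|z-\ell_P(r)|\le C_1Xw(P)\sqrt\vs,\qquad\text{and}\qquad|L(P)-\min G|\le C_\vs X^2w(P)^2\nu^\beta.
\]
\end{cor}

\section{Comparison of two regularizations}\label{sec:unique}

The aim of this section is the following result.

\begin{thm}\label{thm:cauchy}
$\E|R^{\alpha_1}(P_0)-R^{\alpha_2}(P_0)|\to0$ as $|\alpha_1|,|\alpha_2|\to0$.
\end{thm}

By the triangle inequality we may assume that $\alpha_1$ is inviscid, that is, $\nu_1=0$. We write $L^j=L^{\alpha_j}$ and $e=L^1-L^2$. We work with a fixed number $N$ of dyadic levels and assume $|\alpha_j|\le2^{-N}$. The symbol $o(1)$ refers to the limit $|\alpha_1|,|\alpha_2|\to0$ with $N$ fixed.

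\subsection{The entropy of minimizers}

Let $|\alpha|\le2^{-N}$. An \emph{$\alpha$-chain} is a random function $\gamma$ on $2^{-N}\Z\cap[0,1]$ with $\gamma_0=\gamma_1=0$ and the following property. For each dyadic interval $[s,t]$ longer than $2^{-N}$, with midpoint $r$, the point $\gamma_r$ minimizes
\[
z\mapsto L^\alpha(s,\gamma_s;r,z)+L^\alpha(r,z;t,\gamma_t).
\]
Chains are constructed level by level. If $\nu=0$, a minimizer for $P_0$ is a chain.

A \emph{cell} of level $n$ is a map
\[
Q(t,x)=2^{-n}\big(i+t,\ j+(j'-j)t+x\big),\qquad 0\le i<2^n,\quad j,j'\in\Z.
\]
Given a chain, put $\kappa^n_i=\lfloor2^n\gamma(i2^{-n})\rfloor$. Let $Q^n_i$ be the random cell with index $i$ and $(j,j')=(\kappa^n_i,\kappa^n_{i+1})$. In the coordinates of $Q^n_i$, the corresponding piece of $\gamma$ has both endpoints in $[0,1)$.

\begin{lemma}\label{lem:entropy}
There is a universal constant $C_0$ such that for every chain, every $n\le N$, every $\lambda>0$ and every functional $Y\ge0$ of the noise on $[0,1]\times\R$,
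\[
2^{-n}\sum_i\E\,Y[W^{Q^n_i}]\le\frac{C_0+\log\E e^{\lambda Y}}{\lambda}.
\]
\end{lemma}

\begin{proof}
Let $\pi$ be the law of the vector $\kappa^n$ and $H(\kappa^n)=2^nH_n$ its Shannon entropy. For a deterministic vector $\kappa$, let $\Sigma_\kappa$ be the sum of $Y$ over the cells defined by $\kappa$. These cells lie in disjoint time intervals, so $\Sigma_\kappa$ is a sum of $2^n$ independent copies of $Y$. We have
\[
\lambda\Sigma_{\kappa^n}+\log\pi(\kappa^n)\le\log\sum_\kappa\pi(\kappa)e^{\lambda\Sigma_\kappa}.
\]
Taking expectations and using Jensen's inequality gives the claim with $H_n$ in place of $C_0$. It remains to bound $H_n$.

Clearly $H_0=0$ and $\kappa^{n+1}_{2i}-2\kappa^n_i\in\{0,1\}$. By \eqref{eq:affine} and Corollary \ref{cor:mid},
\[
|\kappa^{n+1}_{2i+1}-\kappa^n_i-\kappa^n_{i+1}|\le CX_{2^n\alpha}[W^{Q^n_i}].
\]
By the first part of the proof and Proposition \ref{prop:X}, the average over $i$ of the expectations of the right side is at most $C(1+H_n)$. An integer-valued variable $\xi$ has entropy at most $C+\log(1+\E|\xi|)$. Subadditivity of the entropy and concavity of the logarithm therefore give
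\[
H_{n+1}\le\tfrac12H_n+\tfrac12\log(1+H_n)+C.
\]
Hence $H_n$ is bounded.
\end{proof}

Let $\gamma^1$ be a measurably chosen $\alpha_1$-minimizer for $P_0$, and let $\gamma^2$ be an $\alpha_2$-chain. We consider sums of $L^1$ or $L^2$ over the pieces of $\gamma^1$ or $\gamma^2$ in a partition of $[0,1]$ with points in $2^{-N}\Z$. By Corollary \ref{cor:mid}, both chains are bounded by $(CX_{\alpha_1}+CX_{\alpha_2})^{N+1}$. The same corollary then provides a random variable $\cE\ge0$ with $\E\,\cE=o(1)$ and two properties:
\begin{itemize}
\item refining the partition decreases any of these sums by at most $\cE$;
\item the sum of $L^2$ along $\gamma^2$ over each dyadic level is within $\cE$ of $L^2(P_0)$.
\end{itemize}
The sum of $L^1$ along $\gamma^1$ is always $L^1(P_0)$. We denote by $S_n$ the sum of $L^2$ along $\gamma^1$ over the dyadic partition of level $n$.

We measure the randomness of $e$ at level $n$ by
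\[
v_n=\Var\big((L^{2^n\alpha_1}-L^{2^n\alpha_2})(P_0)\big).
\]

\begin{prop}\label{prop:transfer}
\begin{enumerate}
\item[(a)] $\E(S_N-S_0)\le C_2+o(1)$, where $C_2$ is universal.
\item[(b)] For every $\zeta>0$ there is $\eta>0$, independent of $N$, such that if $v_n\le\eta$ for some $n\le N$, then $\E|e(P_0)-\E e(P_0)|\le\zeta+o(1)$.
\end{enumerate}
\end{prop}

\begin{proof}
Define
\[
E_n=\sup_{x,y\in[0,1]}\big|(U^{2^n\alpha_1}-U^{2^n\alpha_2})(0,x;1,y)\big|,\qquad
\omega_n=\inf_{\lambda>0}\frac{C_0+\log\E e^{\lambda E_n}}{\lambda}.
\]
By Proposition \ref{prop:X}, $\omega_n\le C$. Put $\bar c_n=c_{2^n\alpha_1}-c_{2^n\alpha_2}$, and let $\Sigma^j_n$ be the sum of $e$ along $\gamma^j$ at level $n$. The terms $\Gamma$ in \eqref{eq:affine} cancel in $e$. Hence the $i$-th term of $\Sigma^j_n$ differs from $2^{-n}\bar c_n$ by at most $2^{-n}E_n[W^{Q^n_i}]$, where the cells are those of $\gamma^j$. Lemma \ref{lem:entropy} gives
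\[
\E|\Sigma^j_n-\bar c_n|\le\omega_n,\qquad j=1,2.
\]
The properties of $\cE$ give $\Sigma^1_n-\cE\le e(P_0)\le\Sigma^2_n+\cE$. Since $S_n-S_0=e(P_0)-\Sigma^1_n$, claim (a) follows. We also obtain
\[
\E|e(P_0)-\E e(P_0)|\le2\,\E|e(P_0)-\bar c_n|\le4\omega_n+o(1).
\]

For (b) it remains to see that $\omega_n$ is small when $v_n$ is. For each $(x,y)$, the variable inside the supremum defining $E_n$ is centred with variance $v_n$, by shear invariance. A grid of mesh $1/I$ and the H\"older bound give $\E E_n\le(I+1)\sqrt{v_n}+CI^{-\beta}$. Moreover,
\[
\E e^{\lambda E_n}\le1+\lambda\,\E[E_ne^{\lambda E_n}]\le1+C_\lambda(\E E_n)^{1/2}.
\]
We choose $\lambda$ large, then $I$ large, and then $\eta$ small.
\end{proof}

\subsection{Defects in a typical environment}

The next lemma shows that if $e$ is noticeably random, then with positive probability the minimizers for $\alpha_1$ are not optimal for $\alpha_2$.

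\begin{lemma}\label{lem:typical}
For every $\eta\in(0,1)$ there are $d\in\mathbb N$ and $a\in(0,1/2)$ with the following property. Let $|\alpha_1|,|\alpha_2|\le a$ and $\Var e(P_0)\ge\eta$. Then there are a time $\tau\in2^{-d}\Z\cap(0,1)$ and an event $\mathcal B$, determined by the noise on $[0,1]\times\R$, such that $\p(\mathcal B)\ge a$ and on $\mathcal B$ every $\alpha_1$-minimizer $\gamma$ on $[0,1]$ with $|\gamma_0|,|\gamma_1|\le a$ satisfies
\begin{equation}\label{eq:defect}
L^2(0,\gamma_0;\tau,\gamma_\tau)+L^2(\tau,\gamma_\tau;1,\gamma_1)-L^2(0,\gamma_0;1,\gamma_1)\ge a.
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1:} Let $\langle\cdot\rangle$ be the average for $\alpha_2$ and $P_0$. By \eqref{eq:pisier} and \eqref{eq:area},
\[
\eta\le\int_0^1\E\langle|\gamma^1_r-\gamma_r|\rangle\,\dd r+2a.
\]
The integrand is uniformly H\"older continuous by Lemma \ref{lem:point}, and it vanishes at $0$ and $1$. So if $d$ is large and $a\le\eta/8$, there is $\tau\in2^{-d}\Z\cap(0,1)$ with $\E\langle|\gamma^1_\tau-\gamma_\tau|\rangle\ge\eta/2$.

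\emph{Step 2:} Put $G^j(z)=L^j(0,0;\tau,z)+L^j(\tau,z;1,0)$ and $\vs=\tau(1-\tau)$. Let $z_j$ be a minimizer of $G^j$. If $\nu_j=0$, we take the position at time $\tau$ of the chosen minimizing path. For $\lambda\in(0,1]$ set
\[
Z^j_\pm=\min G^j\mp\lambda z_j-\min_z\{G^j(z)\mp\lambda z\}\ge0,\qquad Z^j=Z^j_++Z^j_-.
\]
Then
\begin{equation}\label{eq:near}
\lambda|z-z_j|\le G^j(z)-\min G^j+Z^j\qquad\text{for all }z.
\end{equation}
Let $\psi$ be the tent function on $[0,1]$ with height $\xi$ at time $\tau$. Applying \eqref{eq:affine} on $[0,\tau]$ and on $[\tau,1]$ gives
\begin{equation}\label{eq:tent}
G^j(z+\xi)=G^j(z)[W^\psi]+\frac{2z\xi+\xi^2}{2\vs}+V^0(\psi).
\end{equation}
With $\xi=\pm\lambda\vs$ this shows that $\E\min_z\{G^j(z)\mp\lambda z\}=\E\min G^j-\lambda^2\vs/2$. Hence $\E Z^j=\lambda^2\vs\le\lambda^2/4$.

If $\nu_2>0$, then \eqref{eq:comp} and Lemma \ref{lem:M}(c) show that $\nu_2\log\langle e^{\pm\lambda(\gamma_\tau-z_2)/\nu_2}\rangle$ is within $C_dX_{\alpha_2}^2a^\beta$ of $Z^2_\pm$. Thus, whether or not $\nu_2$ vanishes,
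\[
\lambda\,\E\langle|\gamma_\tau-z_2|\rangle\le\lambda^2/4+C_da^\beta.
\]
Now define
\[
\mathfrak d=\min_z\sum_{j=1,2}\big(G^j(z)-\min G^j\big).
\]
By \eqref{eq:near}, $\lambda|z_1-z_2|\le\mathfrak d+Z^1+Z^2$. Together with Step 1, this yields
\[
\lambda\eta/2\le\E\,\mathfrak d+3\lambda^2/4+C_da^\beta.
\]
Taking $\lambda=\eta/3$ and $a$ small, we obtain $\E\,\mathfrak d\ge\eta^2/13$.

\emph{Step 3:} Testing with $z=0$ and using Lemma \ref{lem:M}(a), we get $\mathfrak d\le C(X_{\alpha_1}+X_{\alpha_2})^2$. By the Paley--Zygmund inequality there are $K_0$ and $p_1>0$, depending only on $\eta$, such that
\[
\mathcal B=\{\mathfrak d\ge\eta^2/26,\ X_{\alpha_1}+X_{\alpha_2}\le K_0\}
\]
has probability at least $p_1$. Let $\gamma$ be as in the statement, and let $F^j$ be the left side of \eqref{eq:defect} computed with $L^j$. On $\mathcal B$ we have $|\gamma_\tau|\le CK_0$. Proposition \ref{prop:X} and Corollary \ref{cor:mid} give
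\[
\big|F^j-\big(G^j(\gamma_\tau)-\min G^j\big)\big|\le C_dK_0^2a^\beta.
\]
Since $F^1=0$, it follows that $F^2\ge\mathfrak d-C_dK_0^2a^\beta$. This is at least $a$ when $a$ is small, and we may also assume $a\le p_1$.
\end{proof}

\subsection{Defects along the minimizer}

The noise seen along $\gamma^1$ is not typical. We now show that the defects of Lemma \ref{lem:typical} nevertheless occur along it with positive frequency.

\begin{prop}\label{prop:surgery}
For every $\eta\in(0,1)$ there are $q,d\in\mathbb N$ and $c_0>0$, independent of $N$, such that for $|\alpha_1|,|\alpha_2|$ small enough,
\[
q\le m\le N-d\ \text{ and }\ v_m\ge\eta\qquad\Longrightarrow\qquad\E(S_{m+d}-S_m)\ge c_0-o(1).
\]
\end{prop}

\begin{proof}
Take $d$, $a$, $\tau$ and $\mathcal B$ from Lemma \ref{lem:typical}, applied to $2^m\alpha_1$ and $2^m\alpha_2$. For a dyadic interval $I$ of level $m$, consider the sum of $L^2$ along $\gamma^1$, and let $D_I$ be its increase when $I$ is split at the relative position $\tau$. Splitting exactly those intervals with $D_I>0$, we see that
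\[
\sum_ID_I^+\le S_{m+d}-S_m+\cE.
\]
It suffices to bound $\E\sum_ID_I^+$ from below.

\emph{Step 1: Parameters.} All choices in this step depend only on $\eta$. Put $\lambda_0=2(C_0+\log2)$ and $p_0=e^{-\lambda_0}$. Choose $J=2^q\ge4$ with $(1-a)^{J-2}\le p_0/3$, and $K_1$ with $\p(X_\alpha>K_1)\le p_0/3$ for all $|\alpha|\le1$. Set
\[
\delta=\frac a{25J},\qquad K=2J+18K_1+1,
\]
and choose $\sigma\in(0,1/(2J)]$ with $3C_1K_1\sqrt\sigma\le\delta$. Fix a smooth function $\chi$ with $\ind_{[-2\delta,2\delta]}\le\chi\le\ind_{[-3\delta,3\delta]}$. For $1\le l\le J-2$, write $s_l=l/J$ and $t_l=(l+1)/J$, and define
\[
\Phi_l(t,x)=-\frac K\sigma\,\ind_{[s_l-\sigma,s_l]\cup[t_l,t_l+\sigma]}(t)\,\chi(x),\qquad\phi_l=\partial_x\Phi_l\in L^2(\R^2).
\]
The potential $\Phi_l$ consists of two narrow wells, one just before and one just after $[s_l,t_l]$. Finally, choose $K_2$ with $\p(\max_l|W(\phi_l)|>K_2)\le p_0/3$.

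\emph{Step 2: Good cells.} Let $n=m-q$, and assume $2^n\eps_1\le\delta$. Let $\mathcal B_l$ be the event $\mathcal B$ for the noise $W^{T_l}$, where $T_l(t,x)=(l+t,x)/J$. It is determined by the noise on $[s_l,t_l]\times\R$, so the events $\mathcal B_l$ are independent. The event
\[
\mathcal G=\{X_{2^n\alpha_1}\le K_1\}\cap\Big\{\max_l|W(\phi_l)|\le K_2\Big\}\cap\bigcup_l\mathcal B_l
\]
has probability at least $1-p_0$. We write $\mathcal G^Q$ and $\mathcal B^Q_l$ for these events evaluated on $W^Q$, and $Q^n_i$ for the cells of $\gamma^1$. Lemma \ref{lem:entropy} with $Y=\ind_{\mathcal G^c}$ and $\lambda=\lambda_0$ gives
\begin{equation}\label{eq:good}
\sum_i\p\big(\mathcal G^{Q^n_i}\big)\ge2^{n-1}.
\end{equation}

\emph{Step 3: Modification.} Fix a deterministic cell $Q$ of level $n$ with index $i$, and fix $l$. In this step we use the coordinates of $Q$ and measure actions in units of $2^{-n}$. Let $I(i,l)$ be the interval of level $m$ that corresponds to $[s_l,t_l]$. Define
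\[
\mathcal A^Q_l=\big\{|\gamma^1(s_l)|\le5\delta,\ |\gamma^1(t_l)|\le5\delta,\ D_{I(i,l)}\ge a2^{-m}\big\},
\]
where $D_{I(i,l)}$ keeps its original units. Let $\phi=2^n\phi_l\circ Q^{-1}$. Adding $\phi$ to $W$ adds $\phi_l$ to $W^Q$, and we have $\|\phi\|_{L^2}=\|\phi_l\|_{L^2}$ and $W(\phi)=W^Q(\phi_l)$. We claim that, up to a null set,
\begin{equation}\label{eq:incl}
\{Q^n_i=Q\}\cap\mathcal G^Q\cap\mathcal B^Q_l\subset\{W+\phi\in\mathcal A^Q_l\}.
\end{equation}

Up to a constant that does not depend on the path, the shift changes the $\alpha_1$-action of a path $\gamma$ by
\[
\int_0^1(\rho_{2^n\eps_1}*\Phi_l)(t,\gamma_t)\,\dd t\le0,
\]
where $\rho$ is the mollifier of $\alpha_1$. We call the absolute value of this integral the \emph{gain}. Each well contributes at most $K$. It contributes exactly $K$ if the path stays in $[-\delta,\delta]$ during its time window, and nothing while $|\gamma_t|\ge4\delta$.

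Assume that the event on the left of \eqref{eq:incl} occurs. We modify $\gamma^1$ within the time interval of the cell, replacing it by five unshifted minimizers that pass through $x=0$ at the times $s_l-\sigma$, $s_l$, $t_l$ and $t_l+\sigma$. The terms $c\,(t-s)$ cancel. The terms $k$ add at most $2J$, and the six terms $U$ add at most $18K_1$. So the unshifted action increases by at most $K-1$. By Corollary \ref{cor:mid} and the choice of $\sigma$, the new path stays in $[-\delta,\delta]$ during both windows, and its gain is $2K$.

Let $\tilde\gamma=\gamma^1[W+\phi]$. Its unshifted action is at least that of $\gamma^1$. Comparing it with the modified path, we find that its gain is at least $K+1$. Hence $\tilde\gamma$ visits $[-4\delta,4\delta]$ during both windows.

Consider the piece of $\tilde\gamma$ between its last such visit in the first window and its first such visit in the second. This piece has no gain and minimizes the shifted action. Since gains are nonnegative, it also minimizes the unshifted action. Corollary \ref{cor:mid} now gives
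\[
|\tilde\gamma(s_l)|,\ |\tilde\gamma(t_l)|\le5\delta\le a/J.
\]
The shift vanishes during $(s_l,t_l)$. Therefore \eqref{eq:defect} applies to $\tilde\gamma$ on this interval, in the coordinates $Q\circ T_l$, and shows that $D_{I(i,l)}[W+\phi]\ge a2^{-m}$. This proves \eqref{eq:incl}.

\emph{Step 4: Counting.} By the Cameron--Martin formula and \eqref{eq:incl},
\[
\p(\mathcal A^Q_l)=\E\Big[\ind_{\mathcal A^Q_l}(W+\phi)\,e^{-W(\phi)-\|\phi\|_{L^2}^2/2}\Big]\ge c_1\,\p\big(\{Q^n_i=Q\}\cap\mathcal G^Q\cap\mathcal B^Q_l\big),
\]
where $c_1=\exp(-K_2-\|\phi_1\|_{L^2}^2/2)$.

For fixed $i$ and $l$, the events $\mathcal A^Q_l$ of distinct cells are disjoint. Indeed, if two of them occur, the lines $j+(j'-j)t$ of the two cells are within $10\delta$ of each other at the times $s_l$ and $t_l$. Their slopes are integers that differ by at most $20\delta J<1$, so they are equal, and then so are their intercepts. Summing over $Q$, $l$ and $i$, and using \eqref{eq:good}, we obtain
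\[
\sum_I\p\big(D_I\ge a2^{-m}\big)\ge c_12^{n-1}.
\]
Hence $\E\sum_ID_I^+\ge ac_1/(2J)=:c_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cauchy}]
Given $\zeta>0$, take $\eta\in(0,1)$ from Proposition \ref{prop:transfer}(b), and then $q$, $d$ and $c_0$ from Proposition \ref{prop:surgery}. Choose an integer $I$ with $Ic_0>C_2+1$, and put $N=q+Id$.

If $v_m\ge\eta$ for all $m=q,q+d,\dots,N-d$, then $\E(S_N-S_0)\ge Ic_0-o(1)$. For small $|\alpha_1|,|\alpha_2|$ this contradicts Proposition \ref{prop:transfer}(a). So $v_m<\eta$ for some $m$, and Proposition \ref{prop:transfer}(b) yields
\[
\E|R^{\alpha_1}(P_0)-R^{\alpha_2}(P_0)|=\E|e(P_0)-\E e(P_0)|\le\zeta+o(1).\qedhere
\]
\end{proof}

\section{Existence}\label{sec:exist}

We now complete the proof of Theorem \ref{thm:main}.

\subsection{Convergence of the regularized solutions}

By Theorem \ref{thm:cauchy} and \eqref{eq:affine}, $R^\alpha(P)$ converges in $L^1(\Omega)$ for every $P$. In view of Proposition \ref{prop:X}, the field $\bar U^\alpha(P)=R^\alpha(P)+V^0(\ell_P)$ converges locally uniformly on $\Delta$ in every $L^p(\Omega)$. Taking expectations in \eqref{eq:comp} gives
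\[
\tilde\mu_\alpha(s+t)-\tilde\mu_\alpha(s)-\tilde\mu_\alpha(t)=\E\,M^\nu_\vs\big[\bar U^\alpha(0,0;s,\cdot)+\bar U^\alpha(s,\cdot;s+t,0)\big],
\]
and the right side converges by Lemma \ref{lem:M}(b),(c). So any two limit points of the equicontinuous family $\tilde\mu_\alpha$ differ by a continuous additive function that vanishes at $1$. Hence $\tilde\mu_\alpha$ converges.

It follows that $U^\alpha$ converges on $\Delta$ to a field $\mathcal U$, which inherits the bounds of Proposition \ref{prop:X}. We put $\cL=k+\mathcal U$. By scaling, $L^\alpha-c_{\alpha/T}(t-s)$ converges for $0\le s<t\le T$. For $T\ge1$, its expectation at $P_0$ is $c_\alpha-c_{\alpha/T}$, so this difference converges too. This proves the first claim in (i).

For the second claim we may assume $t\le1$, again by scaling. By \eqref{eq:h},
\[
h^\alpha(t,y)-c_\alpha t=M^\nu_tB,\qquad B(z)=h_0(y+z)+U^\alpha(0,y+z;t,y).
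\]
Lemma \ref{lem:M} applies with $Y=C(\|u_0\|_{L^\infty}+X_\alpha)(1+|y|)$. By part (a), $|h^\alpha-c_\alpha t-h_0|\le CY^2t^{\beta/2}$, and the analogous bound holds for $h$. For $t$ away from zero, part (c) replaces $M^\nu_t$ by $M^0_t$ with a vanishing error. Part (b) confines the minimizers to a ball whose radius has bounded moments. The convergence of $U^\alpha$ now gives the rest of (i).

\subsection{Properties of the limit}

\begin{proof}[Proof of Theorem \ref{thm:main}(ii)]
Measurability is inherited from $L^\alpha$, and the composition law follows from Corollary \ref{cor:mid}. By \eqref{eq:affine},
\[
f(\lambda):=\lim_{|\alpha|\to0}(c_{\alpha/\lambda}-c_\alpha)=\lambda^{-1}\E\,\cL(0,0;\lambda,0).
\]
This function is continuous and satisfies $f(\lambda\lambda')=f(\lambda)+f(\lambda')$. So $f(\lambda)=-b\log\lambda$ for some $b\in\R$. Passing to the limit in \eqref{eq:affine}, we get
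\begin{equation}\label{eq:limscale}
\cL(T\mathsf p;T\mathsf q)=\lambda\cL(\mathsf p;\mathsf q)[W^T]-b\lambda(t-s)\log\lambda+\Gamma(\mathsf q)-\Gamma(\mathsf p),
\end{equation}
where $s$ and $t$ are the times of $\mathsf p$ and $\mathsf q$.

Let $G(z)=\cL(0,0;\frac12,z)+\cL(\frac12,z;1,0)$. Then $b\log2=\E[G(0)-\min G]\ge0$. Suppose that $b=0$, so that $0$ is almost surely a minimizer of $G$. By \eqref{eq:tent} with $\vs=1/4$, almost surely
\[
G(z)-G(\xi)\ge4\xi(z-\xi)\qquad\text{for all rational }z,\xi.
\]
This forces $G(z)=G(0)+2z^2$. On the other hand, \eqref{eq:tent} shows that $G(z)-G(0)-2z^2$ is the sum of a term bounded in $L^2(\Omega)$ and a Gaussian variable of variance $|z|/2$. This is a contradiction for large $z$, so $b>0$.

Finally, $c_\alpha\le0$ for every $\alpha$, by testing with the constant path or by Jensen's inequality. Since $c_\alpha-c_{2\alpha}\to-b\log2$, we conclude that $c_\alpha\to-\infty$.
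\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(iii)]
The kernel $\cL$ satisfies \eqref{eq:monge}. We first claim that if $h_{3,0}-h_{2,0}$ is nondecreasing, then so is $h_3(t)-h_2(t)$. Let $y<y'$, let $x$ be a minimizer for $h_3(t,y')$, and let $x'$ be one for $h_2(t,y)$. If $x\le x'$, exchange the endpoints $y$ and $y'$ using \eqref{eq:monge}. If $x>x'$, use $h_{3,0}(x)+h_{2,0}(x')\ge h_{3,0}(x')+h_{2,0}(x)$. In both cases
\[
h_3(t,y')+h_2(t,y)\ge h_3(t,y)+h_2(t,y'),
\]
which is the claim.

Now take $u_{3,0}=\max\{u_{1,0},u_{2,0}\}$. Then $u_3(t)-u_1(t)$ and $u_3(t)-u_2(t)$ are nonnegative measures. The function $h_3(t)-h_2(t)$ lies between the infimum and the supremum of $h_{3,0}-h_{2,0}$. So the mass of $u_3(t)-u_2(t)$ is at most $\|(u_{1,0}-u_{2,0})^+\|_{L^1}$. In the same way $u_3(t)-u_1(t)$ is finite, and (iii) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(iv)]
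We may assume $t<1$. Let $X$ be the constant of Proposition \ref{prop:X} for $\mathcal U$.

\emph{Step 1: H\"older continuity.} Fix $t$ and $\zeta>0$. Consider the maps $T$ of scale $2^{-n}\le t$ that send $(0,0)$ and $(1,0)$ to $(t-2^{-n},2^{-n}j)$ and $(t,2^{-n}j')$, for integers $|j|,|j'|\le4^n$. By the Borel--Cantelli lemma, almost surely $X[W^T]\le C(\omega)2^{\zeta n}$ for all of them.

Let $y$ range over a bounded set. Choosing minimizing midpoints successively, we find points $z_n$ with
\[
h(t,y)=h(t-2^{-n},z_n)+\cL(t-2^{-n},z_n;t,y).
\]
They stay bounded, by Corollary \ref{cor:mid}. By the same corollary and \eqref{eq:limscale}, the slopes $\xi_n=2^n(y-z_n)$ satisfy $|\xi_{n+1}-\xi_n|\le C(\omega)2^{\zeta n}$. Hence $|\xi_n|\le C(\omega)2^{\zeta n}$. For $|y'-y|\le2^{-n}$, \eqref{eq:limscale} then gives
\[
h(t,y')-h(t,y)\le\cL(t-2^{-n},z_n;t,y')-\cL(t-2^{-n},z_n;t,y)\le C(\omega)2^{-(1-\zeta)n}.
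\]
Exchanging $y$ and $y'$ proves the first claim.

\emph{Step 2: $u$ is not a measure.} Fix $(t,y)$ and let $T_n(r,x)=(t+2^{-n}r,y+2^{-n}x)$. Almost surely $X[W^{T_n}]\le n^{1/4}$ for large $n$. Suppose that $h(t,\cdot)$ is differentiable at $y$. Since $h(t,\cdot)$ is bounded below by $-C(\omega)(1+|x|)$, there is $K$ with
\[
h(t,x)\ge h(t,y)-K|x-y|\qquad\text{for all }x.
\]
Put $F(r)=h(r,y)-v^0(r,y)$. For $2^{-n-1}<\sigma\le2^{-n}$, the composition law and \eqref{eq:limscale} yield
\[
\frac{F(t+\sigma)-F(t)}{\sigma}\ge bn\log2-C(K+n^{1/4})^2.
\]
So $F$ has right derivative $+\infty$ at $t$. By the Denjoy--Young--Saks theorem \cite[Chapter IX]{Saks}, a real function can have this property only on a null set. Fubini's theorem now shows that almost surely, for almost every $t$, the function $h(t,\cdot)$ is differentiable at almost no point. It therefore has unbounded variation on every interval, and the proof is complete.
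\end{proof}

\end{document}
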